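# Countable Lebesgue spectrum for time-changes of nilflows

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every nilmanifold that is not a torus, and for almost every nilflow, each smooth time-change is either smoothly trivial or has Lebesgue spectrum of infinite multiplicity. This proves a conjecture of Avila, Forni and Ulcigrai for almost every Heisenberg nilflow and for all those of bounded type, and extends it to arbitrary step.

## 1. Introduction

Let $G$ be a connected, simply connected nilpotent Lie group of step $\nu\ge2$, with Lie algebra $\mathfrak g$. Let $M=\Gamma\backslash G$ be a compact nilmanifold with Haar probability $\mu$. For $X\in\mathfrak g$ put
$$\phi_s(p)=p\exp(sX),\qquad S_tf=\int_0^tf\circ\phi_s\,ds,\qquad A_t=t^{-1}S_t .$$
For a positive $\tau\in C^\infty(M)$, the *time-change* $\phi^\tau$ is the flow of $X/\tau$. It preserves $\tau\mu$, and $\phi^\tau_{S_s\tau(p)}(p)=\phi_s(p)$.

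If $\tau-\tau'=Xu$, then $p\mapsto\phi^{\tau'}_{u(p)}(p)$ conjugates $\phi^\tau$ to $\phi^{\tau'}$. The time-change is *smoothly* (or *measurably*) *trivial* if $\tau$ is cohomologous in this way to a constant, with $u$ smooth (or measurable).

### Previous results

- Avila, Forni and Ulcigrai [AFU] proved mixing for the non-trivial members of a dense class of time-changes of Heisenberg nilflows. They conjectured that these flows have countable Lebesgue spectrum (see also their Question (e)).
- Forni and Kanigowski [FK1] proved decay of correlations for a generic class of time-changes of almost every Heisenberg nilflow, with a polynomial rate for bounded type. They explicitly left absolute continuity open. Still in the Heisenberg case, they obtained multiple mixing for bounded type [FK2] and a weak mixing dichotomy for general smooth time-changes [FK3].
- In higher step, Ravotti [R] and Avila, Forni, Ravotti and Ulcigrai [AFRU] proved that, within a dense class, measurably non-trivial time-changes are mixing. Problem 1 of [AFRU] asks about all smooth time-changes. Problem 2 asks for an effective description of the measurably trivial ones.

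To my knowledge, the spectral type was not known for any non-trivial time-change of a Diophantine nilflow. The method used for horocycle and Kochergin flows [FU, FFK] needs square-integrable correlations. As [FK1] explains, it fails here because the shear grows only like $\sqrt t$.

### New results

**Theorem.** There is a set of full Lebesgue measure in $\mathfrak g$ such that the following holds for each $X$ in this set and every positive $\tau\in C^\infty(M)$. The limit
$$\operatorname{var}(\tau)=\lim_{t\to\infty}t^{-1}\|S_t\tau-t\mu(\tau)\|_2^2$$
exists, and:

1. if $\operatorname{var}(\tau)=0$, then $\phi^\tau$ is smoothly trivial;
2. if $\operatorname{var}(\tau)>0$, then $\phi^\tau$ has Lebesgue spectrum of infinite multiplicity on the orthogonal complement of the constants.

Case 2 holds for an open dense set of $\tau$. For the three-dimensional Heisenberg group, the set contains every $X$ whose projection to $\mathbb T^2$ has irrational slope of bounded type.

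**Corollary.** For these $X$, every measurably non-trivial smooth time-change is mixing. Measurable triviality, smooth triviality and $\operatorname{var}(\tau)=0$ are equivalent.

Indeed, Lebesgue spectrum implies mixing, while a measurably trivial time-change has non-constant eigenfunctions. This answers Questions (a), (b), (c), (e) of [AFU] and Problems 1 and 2 of [AFRU] for almost every nilflow.

The remaining null set of nilflows is not treated. Some restriction on $X$ is necessary for the dichotomy: over a suitable Liouville flow on $\mathbb T^2$, the pull-back of a non-trivial smooth time-change is neither smoothly trivial nor mixing.

### Method

Fernández, Richard and Tiedra de Aldecoa [FRT, §3.3] average a conjugate operator along the dynamics. The commutator then becomes a Birkhoff sum of the derivative of the cocycle, and a lower bound on this sum gives absolute continuity (see also [T]).

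We apply this idea to the unitaries $\mathcal U_sf=e^{-i\lambda S_s\tau}f\circ\phi_s$, with two conjugate operators $Y$ and $Z=[X,Y]$, where $Z$ is central:
$$Z\mathcal U_s-\mathcal U_sZ=-i\lambda\,(ZS_s\tau)\,\mathcal U_s,\qquad (Y+sZ)\mathcal U_s-\mathcal U_sY=-i\lambda\,\big((Y+sZ)S_s\tau\big)\,\mathcal U_s .$$
Both Birkhoff integrals have mean zero, so neither commutator has a sign. Our substitute for positivity is Proposition 4. After one small set of endpoints is removed, the two commutators are never small together during a whole range of times $[T^{1-\varepsilon},T]$. Removing a small set changes spectral measures little in total variation, so square-integrable correlations are not needed.

The induction over central extensions follows [R, AFRU]. The use of long flow boxes to obtain infinite multiplicity adapts an idea of [FFK].

## 2. Good nilflows

Let $\mathfrak g=\mathfrak g_1\supset\dots\supset\mathfrak g_\nu\neq0$ be the lower central series. Let $\pi:M\to\mathbb T^d$ be the abelianization, so $d\ge2$, and let $\bar X\in\mathbb R^d$ be the image of $X$.

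The central torus with Lie algebra $\mathfrak g_\nu$ acts on $M$. The quotient is a nilmanifold $M'$ of step $\nu-1$. Accordingly $L^2(M)=\bigoplus_\chi L^2_\chi$, where $\chi$ runs over a lattice in $\mathfrak g_\nu^*$ and $W\in\mathfrak g_\nu$ acts on $L^2_\chi$ as $i\chi(W)$. We write $f=\sum f_\chi$, so that $f_0$ is a function on $M'$. For smooth $f$, every $C^r$ norm of $f_\chi$ decays faster than any power of $|\chi|$.

If $Y\in\mathfrak g_{\nu-1}$ and $Z=[X,Y]$, then
$$Z(f\circ\phi_s)=(Zf)\circ\phi_s,\qquad Y(f\circ\phi_s)=((Y-sZ)f)\circ\phi_s. \tag{1}$$

**Scales.** For large $T$ put
$$\delta_k=T^{-18^{1-k}/10}\quad(1\le k\le39),\qquad h=\delta_{39},\qquad B=h^{-1/1600}=:T^{\varepsilon},$$
$$\Lambda=\log T,\qquad N=\lfloor\sqrt\Lambda\rfloor,\qquad a_j=h^{3/4}T^{1/2}\Lambda^{2j},\qquad \ell_j=\Lambda a_j^2\quad(0\le j\le N).$$
Thus $\varepsilon>0$ is an absolute constant. We always take $T=T_n=\exp((1+\varepsilon/2)^n)$ with $n$ large. Constants $c,C$ do not depend on $n$. We have
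$$T_{n-1}\ge T/\sqrt B,\qquad \ell_j\ge T^{1/2},\qquad \Lambda\ell_j\le hT/\Lambda. \tag{2}$$

Put $V_\ell g=\ell^{-1}|S_\ell g|^2$. Call $X$ *good* if the following hold.

- **(G1)** For $\xi\in\mathbb Z^d\setminus\{0\}$, we have $|\xi\cdot\bar X|\ge c|\xi|^{-C}$ and $\operatorname{dist}(\xi,\mathbb R\bar X)\ge c|\xi|^{-11/10}$.
- **(G2)** For some $Y\in\mathfrak g_{\nu-1}$, the element $Z=[X,Y]$ satisfies $|\chi(Z)|\ge c|\chi|^{-C}$ for all $\chi\ne0$.
- **(G3)** If $\nu\ge3$, the projection of $X$ to $M'$ is good.
- **(G4)** For each real smooth $g$ with $g_0=0$ and all large $n$,
$$\frac1N\sum_{j<N}\Big(\|V_{\ell_j}g\|_2^2+\Lambda\,\|A_{\Lambda\ell_j}V_{\ell_j}g-\mu(V_{\ell_j}g)\|_2^2\Big)\le C_g\,n^2 .$$

We prove the Theorem for good $X$. The first lemma is close to results of Flaminio and Forni [FF].

**Lemma 1.** Assume (G1)–(G3), and let $f$ be smooth.

(a) For some fixed $r$, $\|S_tf-t\mu(f)\|_2\le C|t|^{1/2}\|f\|_{C^r}$. The limit $\operatorname{var}(f)$ exists and equals $\sum_\chi\operatorname{var}(f_\chi)$.

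(b) If $\operatorname{var}(f)=0$, then $f-\mu(f)=Xu$ with $u$ smooth.

*Proof.* On a torus both statements follow from (G1) and Fourier series. By induction on $\nu$ and orthogonality, we may assume $f_0=0$.

(a) For smooth $f,f'\in L^2_\chi$ and $\zeta=\chi(Z)$, (1) gives
$$i\zeta t\langle f\circ\phi_t,f'\rangle=\langle (Yf)\circ\phi_t,f'\rangle+\langle f\circ\phi_t,Yf'\rangle .$$
Iterate this and sum over $\chi$ using (G2). Whenever $f_0=0$, we get
$$|\langle f\circ\phi_t,f'\rangle|\le C(1+|t|)^{-3}\|f\|_{C^r}\|f'\|_{C^r}.$$
This proves (a), with $\operatorname{var}(f)=\int_{\mathbb R}\langle f\circ\phi_t,f\rangle\,dt$.

(b) First let $f\in L^2_\chi$. The Hermitian form $\int\langle f\circ\phi_t,f'\rangle dt$ is non-negative. By Cauchy–Schwarz, $\int_{\mathbb R}f\circ\phi_t\,dt=0$ as a distribution.

The operator $Q=Y/(i\zeta)$ is self-adjoint on $L^2_\chi$. Take a smooth $\theta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and set
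$$u=-\int_0^\infty\theta(Q)(f\circ\phi_t)\,dt+\int_{-\infty}^0(1-\theta(Q))(f\circ\phi_t)\,dt .$$
By (1), $\theta(Q)(f\circ\phi_t)=(\theta(Q-t)f)\circ\phi_t$. So both integrands decay in $L^2$ faster than any power of $|t|$.

For $W\in\mathfrak g$, the commutator $[W,Q]$ is a scalar on $L^2_\chi$, and the Weyl relations give $[W,\theta(Q)]=[W,Q]\theta'(Q)$. Hence $\theta(Q)$ is bounded on every Sobolev space, and the Sobolev norms of the integrands grow at most polynomially in $t$. By interpolation, the integrals converge in every Sobolev space.

As a distribution, $u=-\int_0^\infty f\circ\phi_t\,dt$, so $Xu=f$. All constants are polynomial in $|\chi|$, so the solutions can be summed over $\chi$. ∎

## 3. Almost every nilflow is good

**Proposition 2.** Almost every $X$ is good. So is every three-dimensional Heisenberg $X$ of bounded type.

*Proof.* Condition (G1) holds almost everywhere by Borel–Cantelli, and (G3) by induction.

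For $\chi\neq0$, the bilinear form $\chi([X,Y])$ on $\mathfrak g\times\mathfrak g_{\nu-1}$ has norm at least $c$. In a fixed ball, its modulus is at most $\eta$ on a set of measure $O(\eta^{1/2})$. By Borel–Cantelli and Fubini, we can fix one $Y$ and one exponent for which (G2) holds for almost every $X$.

Fix such an $X$. All the vectors $X+\alpha Y$ give the same $Z$. Let $\mathbb E$ denote integration in $\alpha$ against a smooth, compactly supported, non-negative weight equal to $1$ on $[-1,1]$. Under $\mathbb E$, the flow is that of $X+\alpha Y$. In addition to (1), we have
$$\partial_\alpha(f\circ\phi_s)=\big((sY-\tfrac12s^2Z)f\big)\circ\phi_s. \tag{3}$$

Let $f\in L^2_\chi$ and $f'\in L^2_{\chi'}$ be smooth, with $\chi,\chi'\ne0$. Put $\zeta=\chi(Z)$, $\zeta'=\chi'(Z)$ and $v_\ell=\ell^{-1}S_\ell f\,\overline{S_\ell f'}$. In this proof, $\lesssim$ allows a factor polynomial in $|\chi|$, $|\chi'|$ and fixed $C^r$ norms of $f,f'$. We claim that, for $1\le\Lambda\le\ell$,
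$$\mathbb E\|v_\ell\|_2^2\lesssim1,\qquad \mathbb E\|A_{\Lambda\ell}(v_\ell-v_\Lambda)\|_2^2\lesssim\Lambda^{-1}. \tag{4}$$

The computation is modelled on the fourth moment of Weyl sums. Define
$$\mathcal I(s_1,s_2,s_3,s_4)=\mathbb E\int(f\circ\phi_{s_1})(\bar f'\circ\phi_{s_2})(\bar f\circ\phi_{s_3})(f'\circ\phi_{s_4})\,d\mu .$$
This is unchanged by a common translation of the $s_i$. For $k=1,2$ put $\theta_k=\zeta(s_1^k-s_3^k)-\zeta'(s_2^k-s_4^k)$. Five integrations by parts, along $Y$ using (1) or in $\alpha$ using (3), give respectively
$$|\mathcal I|\lesssim(1+|\theta_1|)^{-5},\qquad |\mathcal I|\lesssim\Big(1+\frac{|\theta_2|}{1+\max|s_i|}\Big)^{-5}. \tag{5}$$

*Equal characters.* Let $\chi=\chi'$ and take $(s_1,\dots,s_4)=(x,0,x+y+z,y)$. Then $\theta_1=-\zeta z$ and $\theta_2=-\zeta(2xy+2z(x+y)+z^2)$.

If $\min(|x|,|y|)\ge1+10|z|$, then $|\theta_2|\ge|\zeta xy|$ and we use the second bound in (5). Otherwise we use the first. In both cases
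$$|\mathcal I|\lesssim(1+|z|)^{-2}(1+\min(|x|,|y|))^{-3}.$$
Consequently, if $\kappa$ is supported in a square of side $R$ and $|\kappa(s,s')|\le\kappa_0(s-s')\le1$, then
$$\mathbb E\Big\|\iint\kappa(s,s')(f\circ\phi_s)(\bar f'\circ\phi_{s'})\,ds\,ds'\Big\|_2^2\lesssim R\int\kappa_0(x)\Big(1+\frac R{(1+|x|)^3}\Big)dx. \tag{6}$$
Taking $R=\ell$ and $\kappa_0=1_{[-\ell,\ell]}$ gives the first bound in (4).

For the second, consider the kernel of $S_{\Lambda\ell}(v_\ell-v_\Lambda)$. For $\ell\le s'\le\Lambda\ell$ it equals $(1-|x|/\ell)_+-(1-|x|/\Lambda)_+$, where $x=s-s'$. This is at most $\min(1,|x|/\Lambda)1_{|x|\le\ell}$, so (6) bounds the contribution of this part by $\Lambda\ell^2$. The rest of the kernel lies in two squares of side $3\ell$ and contributes $\lesssim\ell^2$. Dividing by $(\Lambda\ell)^2$ proves (4) in this case.

*Different characters.* The first bound in (4) follows from the previous case by Cauchy–Schwarz. In the expansion of $\mathbb E\langle v_\ell\circ\phi_t,v_\ell\rangle$ we have $\theta_1=(\zeta-\zeta')t+O((|\zeta|+|\zeta'|)\ell)$. So (G2) and the first bound in (5) give
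$$|\mathbb E\langle v_\ell\circ\phi_t,v_\ell\rangle|\lesssim\min(1,\ell^2/t^2).$$
Hence $\mathbb E\|A_Rv_\ell\|_2^2\lesssim\ell/R$. The same holds with $\Lambda$ in place of $\ell$, and (4) follows.

*A null set independent of $g$.* Take an orthonormal basis $(e_i)$ of $\bigoplus_{\chi\ne0}L^2_\chi$ consisting of Laplace eigenfunctions for a left-invariant metric. Choose each $e_i$ in one $L^2_\chi$, and order them by eigenvalue. Their characters and $C^r$ norms grow polynomially in $i$. Let $v^{ik}_\ell$ be $v_\ell$ for the pair $(e_i,e_k)$. For a large fixed $b$, put
$$\Delta_X(\ell,\Lambda)=\sum_{i,k\ge1}(ik)^{-b}\Big(\|v_\ell^{ik}\|_2+\Lambda^{1/2}\|A_{\Lambda\ell}(v^{ik}_\ell-v^{ik}_\Lambda)\|_2\Big).$$
By (4) and Minkowski's inequality, $\int_{-1}^1\Delta_{X+\alpha Y}(\ell,\Lambda)^2d\alpha\le C_X$. By Markov, Borel–Cantelli and Fubini, almost every $X$ satisfies
$$N^{-1}\sum_{j<N}\Delta_X(\ell_j,\Lambda)^2\le n^2\quad\text{for all large } n.$$

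The coefficients of a smooth $g$ in this basis are $O(i^{-b})$. So, if $g_0=0$, then $\|V_\ell g\|_2\le C_g\Delta_X$ and
$$\|A_{\Lambda\ell}V_\ell g-\mu(V_\ell g)\|_2\le C_g\Lambda^{-1/2}\Delta_X+\|A_{\Lambda\ell}V_\Lambda g-\mu(V_\Lambda g)\|_2 .$$
By Lemma 1(a), the last term is at most $C_g\Lambda^C\ell^{-1/2}$. Since $\ell_j\ge T^{1/2}$, (G4) follows.

*Bounded type.* Here (G1)–(G3) are immediate. By the same expansion of $g$, it suffices to show, without averaging in $\alpha$, that $\|v_\ell\|_2\lesssim1$ and $\|A_{\Lambda\ell}v_\ell-\mu(v_\ell)\|_2\lesssim\Lambda^{-1/2}$. The first bound in (5) does not use $\mathbb E$, so different characters are handled as above once we treat $\chi=\chi'$.

In that case $u_x=(f\circ\phi_x)\bar f'$ is a function on $\mathbb T^2$. Integration by parts along $X$ and $Y$ gives
$$|\hat u_x(\xi)|\lesssim(1+|\xi\cdot\bar X|+|2\pi\xi\cdot\bar Y+\zeta x|)^{-4},\quad\text{hence}\quad\int_{-\ell}^\ell|\hat u_x(\xi)|\,dx\lesssim(1+|\xi|/\ell)^{-2}.$$
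Now $v_\ell=\ell^{-1}\int_{-\ell}^\ell\int_{I_x}u_x\circ\phi_s\,ds\,dx$, with intervals $I_x\subset[0,\ell]$. Therefore $|\mu(v_\ell)|\lesssim1$ and, for $\xi\ne0$,
$$|\hat v_\ell(\xi)|+\Lambda\,|\widehat{A_{\Lambda\ell}v_\ell}(\xi)|\lesssim(1+|\xi|/\ell)^{-2}(\ell\,|\xi\cdot\bar X|)^{-1}.$$
The numbers $\xi\cdot\bar X$ with $|\xi|\le R$ are $c/R$-separated, so $\sum_{0<|\xi|\le R}|\xi\cdot\bar X|^{-2}\le CR^2$. Parseval's identity and a dyadic summation finish the proof. ∎

From now on $X$ is good, and $Y,Z$ are as in (G2).

## 4. Ergodic integrals are rarely small

**Lemma 3.** Let $g$ be real and smooth, with $g_0=0$ and $\operatorname{var}(g)>0$. With $H=hT$,
$$\varrho_n:=\frac1H\int_0^H\mu\big(|S_tg|\le h^{3/4}T^{1/2}\big)\,dt\le Cn\Lambda^{-1/4}.$$

*Proof.* On $M\times\mathbb R$, the flow $\Theta_r(p,t)=(\phi_rp,t+r)$ preserves $P=\mu\times dt/H$. The function $\beta(p,t)=\int_{-t}^0g(\phi_sp)\,ds$ satisfies $\beta\circ\Theta_r-\beta=S_rg$. Put
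$$E_j=\{0\le t\le H,\ |\beta|\le a_j\}.$$
These sets increase with $j$, and $\varrho_n=P(E_0)\le P(E_j)\le1$.

Let $0\le r\le\Lambda\ell_j=\Lambda^2a_j^2$. If $\Theta_r$ moves a point of $E_j$ out of $E_j$, then $t+r>H$, or $|S_rg|>a_{j+1}-a_j$, or the image lies in $E_{j+1}\setminus E_j$. By (2), Lemma 1(a) and Chebyshev's inequality,
$$P(\Theta_rE_j\setminus E_j)=P(E_j\setminus\Theta_r^{-1}E_j)\le\eta_j:=P(E_{j+1}\setminus E_j)+C/\Lambda .$$

Let $V=V_{\ell_j}g$. On $E_j\cap\Theta_{\ell_j}^{-1}E_j$ we have $|S_{\ell_j}g|\le2a_j$, so $V\le4/\Lambda$. The set $\Theta_rE_j\subset M\times[0,2H]$ is contained in this intersection up to a set of measure $2\eta_j$. By Cauchy–Schwarz,
$$\int_{E_j}V\circ\phi_r\,dP=\int_{\Theta_rE_j}V\,dP\le4/\Lambda+2\|V\|_2\sqrt{\eta_j}.$$
Averaging over $r\in[0,\Lambda\ell_j]$ gives
$$\varrho_n\,\mu(V)\le4/\Lambda+2\|V\|_2\sqrt{\eta_j}+\|A_{\Lambda\ell_j}V-\mu(V)\|_2 .$$
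For large $n$ we have $\mu(V)\ge\operatorname{var}(g)/2$. Also $\sum_{j<N}\eta_j\le C$. Average over $j<N$ and apply Cauchy–Schwarz and (G4). This gives $\varrho_n\le CnN^{-1/2}$. ∎

## 5. The commutator estimate

In Sections 5 and 6 we assume $\operatorname{var}(\tau-\tau_0)>0$. Then, for all $k\ge1$,
$$\operatorname{var}(Z^k\tau)=\sum_{\chi\neq0}\chi(Z)^{2k}\operatorname{var}(\tau_\chi)>0 .$$

For $k\ge1$ and $j\geq0$ define, in rescaled time,
$$b_k(p,x)=T^{-1/2}S_{xT}(Z^k\tau)(p),\qquad m_{k,j}(p,t)=\int_0^t(t-x)^j\,db_k(p,x),\qquad J_k=\max_{0\le j\le k}|m_{k,j}| .$$
Up to normalization and a negligible error, $m_{1,0}$ and $m_{1,1}$ are the two commutators of the introduction.

Let $|t|\le1$ and $W_t=tZ+T^{-1}Y$. We have $m_{k,0}=b_k$ and, using (1),
$$\partial_tm_{k,j}=j\,m_{k,j-1}\ \ (j\ge1),\qquad Zm_{k,j}=m_{k+1,j},\qquad W_t^{\,i}m_{k,j}=m_{k+i,j+i}+O(T^{-1/2}). \tag{7}$$
By the first identity and Lemma 1(a), $\|m_{k,j}(\cdot,t)\|_2\le C$.

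Put $k_0=10d+50$. Call $p$ *regular* if $|b_k(p,x)|\le B|x|^{1/2}$ for all $|x|\le2$ and $1\le k\le k_0$. At a regular point, $|m_{k,j}(p,t)|\le B$ for $|t|\le1$ and $k\le k_0$.

**Proposition 4.** There are Borel sets $\mathcal B_n$, containing all non-regular points, with $\mu(\mathcal B_n)\le C\Lambda^{-1/9}$ and with the following property:
$$B^{-1}\le|t|\le1,\quad p\notin\mathcal B_n,\quad \phi_{tT}p\notin\mathcal B_n\quad\Longrightarrow\quad J_1(p,t)>T^{-1/10}.$$

*Proof.* **Step 1: most points are regular.** We use the Rademacher–Menshov argument. Let $f=Z^k\tau$. Up to a remainder of length at most $1$, an interval $[0,t]\subset[0,2^i]$ is a union of dyadic intervals, at most one of each length $2^l$ with $0\le l\le i$. For each $l$, bound the largest integral over such an interval by the square root of the sum of the squares. Lemma 1(a) then gives
$$\Big\|\sup_{|t|\le2^i}|S_tf|\Big\|_2\le C(i+1)2^{i/2}.$$
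Summing over $i$, the function $\sup_{0<|t|\le2T}|t|^{-1/2}|S_tf|$ has $L^2$ norm at most $C\Lambda^2$. So the non-regular points have measure at most $C\Lambda^4B^{-2}$.

**Step 2: off a small set, $J_1\le\delta_1$ forces $J_{39}\le h$.** This step is a quantitative form of the Sard–Bulinskaya argument against double zeros.

Let $v$ be real and smooth, and let $D\in\mathfrak g$. Integrating $\max(-a,\min(v,a))\,D^2v$ by parts gives
$$\mu(|v|\le a,\ |Dv|\ge a')\le a\,(a')^{-2}\|D^2v\|_1. \tag{8}$$
For $1\le k\le38$ write $\gamma=\delta_{k+1}$, so that $\delta_k=\gamma^{18}$ and $B\gamma\to0$. Let $\mathcal E$ be the union of the sets
$$\{|m_{k,j}(\cdot,t')|\le\gamma^{17},\ |Dm_{k,j}(\cdot,t')|\ge\gamma^2\}$$
over $1\le j\le k\le38$, $t'\in\gamma^{12}\mathbb Z\cap[-1,1]$ and $D\in\{Z,W_{t'}\}$. By (7) and (8), each $k$ contributes measure at most $C\gamma^{-12+17-4}=C\gamma$. So $\mu(\mathcal E)\le Ch$.

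Suppose that $p$ and $q=\phi_{tT}p$ are regular and outside $\mathcal E$, with $B^{-1}\le|t|\le1$. We claim that
$$J_k(p,t)\le\delta_k\quad\Longrightarrow\quad J_{k+1}(p,t)\le\delta_{k+1}. \tag{9}$$

Choose a grid point $t'$ with $|t-t'|\le\gamma^{12}$, and let $1\le j\le k$. For $x$ between $t$ and $t'$,
$$|m_{k,j-1}(p,x)-m_{k,j-1}(p,t)|\le CB\gamma^6 .$$
For $j=1$ this is the regularity of $q$. For $j\ge2$ it follows from (7) and the regularity of $p$.

Both $m_{k,j}(p,t)$ and $m_{k,j-1}(p,t)$ are $O(\gamma^{18})$. Integrating from $t$ to $t'$ therefore gives $|m_{k,j}(p,t')|\le CB\gamma^{18}\le\gamma^{17}$. Since $p\notin\mathcal E$, both $Zm_{k,j}$ and $W_{t'}m_{k,j}$ have modulus below $\gamma^2$ at $(p,t')$. Apply (7), and return from $t'$ to $t$ at a cost $CB\gamma^{12}$. We obtain
$$|m_{k+1,j}(p,t)|\le2\gamma^2\qquad(1\le j\le k+1). \tag{10}$$

For $j=0$ we reverse the orbit segment. For all $k,j$,
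$$m_{k,j}(q,-t)=-\int_0^t(-x)^j\,db_k(p,x).$$
Hence $J_k(q,-t)\le2^k\delta_k$, and the same argument proves (10) at $(q,-t)$. Moreover
$$t\,m_{k+1,0}(p,t)=m_{k+1,1}(p,t)+m_{k+1,1}(q,-t).$$
So $|m_{k+1,0}(p,t)|\le4B\gamma^2\le\gamma$, which proves (9).

**Step 3: $J_{39}\le h$ is rare.** Consider the closed set
$$\mathcal F=\{p:\ J_{39}(p,t)\le h\text{ for some } t\text{ with }B^{-1}\le|t|\le1\}.$$
Fix a regular $p$ and write $b=b_{39}(p,\cdot)$, so that $|b|\le2B$ on $[-1,2]$. We estimate the measure of $E=\{x\in[0,1]:\phi_{xT}p\in\mathcal F\}$.

Each $x\in E$ has a partner $x^*$, with $B^{-1}\le|x^*-x|\le1$, such that
$$\Big|\int_x^{x^*}P\,db\Big|\le Ch\|P\|\qquad\text{whenever }\deg P\le39. \tag{11}$$
Here $\|P\|$ is the largest modulus of a coefficient. Put $r=h^{1/20}$. Divide $E$ into $O(r^{-2})$ classes, according to the square of an $r$-grid that contains $(x,x^*)$. Define the plane curve
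$$\Psi(x)=\Big(\int_0^xdb(s),\ \int_0^xs\,db(s)\Big).$$

*The image under $\Psi$ of each class has diameter at most $CB^{40}h$.* To see this, let $x,y$ be in one class and let $i\in\{0,1\}$. By Hermite interpolation, there is a $P$ of degree at most $39$ such that $P(s)-s^i$ is divisible by $(s-x)^{20}$ and $P(s)$ is divisible by $(s-x^*)^{20}$. Rescaling $x,x^*$ to $0,1$ shows that $\|P\|\le CB^{39}$. By (11) for $x$ and for $y$,
$$\int_x^yP\,db-\int_{x^*}^{y^*}P\,db=O(B^{39}h).$$
Integration by parts bounds both $\int_{x^*}^{y^*}P\,db$ and $\int_x^y(P-s^i)\,db$ by $CB^{40}r^{20}=CB^{40}h$. So $\int_x^ys^i\,db=O(B^{40}h)$, as asserted.

It follows that every difference $\Psi(y)-\Psi(x)$ with $x,y\in E$ lies within $CB^{40}h$ of one of $O(r^{-4})$ fixed vectors $(z_0,z_1)$.

The direction of a short chord of $\Psi$ locates its endpoints. Suppose that $x,y\in E$ satisfy $|x-y|\le h$ and $|b(y)-b(x)|>h^{3/4}$. Since $\int_x^y(s-x)\,db=O(Bh)$, the corresponding vector satisfies
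$$|z_0|\ge h^{3/4}/2,\qquad|z_1-xz_0|\le CB^{40}h .$$
So $x$ lies within $CB^{40}h^{1/4}=CB^{40}r^5$ of $z_1/z_0$. All such $x$ are therefore covered by a finite union $U$ of intervals with $|U|\le CB^{40}r=Ch^{1/40}$.

Any two points $x,y\in E\setminus U$ at distance at most $h$ satisfy $|b(y)-b(x)|\le h^{3/4}$. Split $[0,1]$ into at most $2/h$ intervals of length at most $h$. Cauchy–Schwarz gives
$$|E\setminus U|^2\le\frac4h\int_0^1\!\!\int_0^h1_{\{|b(x+s)-b(x)|\le h^{3/4}\}}\,ds\,dx .$$
The integral of the right side over $p\in M$ is $4\varrho_n$, with $g=Z^{39}\tau$ in Lemma 3. By invariance of $\mu$, the integral of $|E|$ over $p\in M$ is $\mu(\mathcal F)$. Hence
$$\mu(\mathcal F)\le C\Lambda^4B^{-2}+Ch^{1/40}+2\sqrt{\varrho_n}\le C\Lambda^{-1/9}.$$

Let $\mathcal B_n$ be the union of $\mathcal E$, $\mathcal F$ and the non-regular points. If both endpoints are outside $\mathcal B_n$ and $J_1(p,t)\le\delta_1=T^{-1/10}$, then iterating (9) gives $p\in\mathcal F$, a contradiction. ∎

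## 6. The spectrum when $\operatorname{var}(\tau-\tau_0)>0$

Define spectral measures by $\int(f\circ\phi^\tau_t)\bar g\,\tau\,d\mu=\int e^{i\lambda t}d\sigma_{f,g}(\lambda)$. For $w\in C_c^\infty(\mathbb R)$ put
$$\hat w(\lambda)=\frac1{2\pi}\int w(t)e^{-i\lambda t}dt,\qquad \mathcal D_w[f,g]=\hat w*\sigma_{f,g}.$$
Then
$$\|\mathcal D_w[f,g]\|_{L^1(\mathbb R)}\le C\|\hat w\|_1\|f\|_2\|g\|_2 . \tag{12}$$
For bounded Borel $f,g$, the substitution $t=S_s\tau(p)$ gives
$$\mathcal D_w[f,g](\lambda)=\frac1{2\pi}\int_{\mathbb R}\int_Me^{-i\lambda S_s\tau}\,w(S_s\tau)\,\big((\tau f)\circ\phi_s\big)\,\overline{\tau g}\;d\mu\,ds. \tag{13}$$

Fix a smooth $\vartheta:\mathbb R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Put
$$\vartheta_n(t)=\vartheta\big(2t/(T_n\min\tau)\big),\qquad w_n=\vartheta_n-\vartheta_{n-1}.$$
The norms $\|\hat w_n\|_1$ are bounded. If $w_n(S_s\tau)\ne0$, then $T/B\le cT_{n-1}\le|s|\le T$.

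Let $I$ be a bounded open interval with $0\notin\bar I$. The measures $\mathcal D_{\vartheta_n}[f,g]\,d\lambda$ converge weakly to $\sigma_{f,g}$. Therefore, if $\sum_n\|\mathcal D_{w_n}[f,g]\|_{L^1(I)}<\infty$, then for every $n_0$,
$$\sigma_{f,g}=\Big(\mathcal D_{\vartheta_{n_0}}[f,g]+\sum_{n>n_0}\mathcal D_{w_n}[f,g]\Big)d\lambda\quad\text{on }I. \tag{14}$$

We use the commuting vector fields $D_1=Z$ and $D_2=T^{-1}Y$, with multi-index notation $D^\alpha$.

**Lemma 5.** There are Borel functions $\psi_n:M\to[0,1]$ with $\sum_n\|1-\psi_n\|_2<\infty$ and with the following property. Suppose that smooth $f,g$ satisfy
$$\|D^\alpha f\|_\infty+\|D^\alpha g\|_\infty\le C_0T_n^{\,d+|\alpha|/5}\qquad(|\alpha|\le k_0). \tag{15}$$
Then
$$\|\mathcal D_{w_n}[f,g]\|_{L^1(I)}\le C\big(\|(1-\psi_n)f\|_2\|g\|_2+\|f\|_2\|(1-\psi_n)g\|_2+T_n^{-1}\big),$$
where $C$ depends on $f,g$ only through $C_0$.

*Proof.* Put $\rho=T^{-1/5}$ and $R_{y,z}p=p\exp(\rho yD_2+\rho zD_1)$. Take a non-negative $\varphi\in C_c^\infty(\mathbb R^2)$ equal to $1$ on $[-2,2]^2$. Set
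$$\beta(p)=\iint\varphi(y,z)1_{\mathcal B_n}(R_{y,z}p)\,dy\,dz,\qquad\psi_n=\vartheta(2\beta).$$
By Markov's inequality, $\|1-\psi_n\|_2^2\le C\mu(\mathcal B_n)$, which decays exponentially in $n$.

The function $\psi_n$ is smooth along the orbits of the measure-preserving $\mathbb R^2$-action $R$, with $|D^\alpha\psi_n|\le C_\alpha\rho^{-|\alpha|}$. This suffices for integration by parts along $D_1,D_2$. By (12), it remains to prove
$$\sup_I|\mathcal D_{w_n}[\psi_nf,\psi_ng]|\le C/T .$$

In (13), fix $s=tT$ with $B^{-1}\le|t|\le1$. Put $\Phi=T^{-1/2}S_s\tau$, so that the phase is $-\lambda T^{1/2}\Phi$. Only points with $\beta(p)\le1$ and $\beta(\phi_sp)\le1$ contribute. Fix such a $p$.

We have $\phi_sR_{y,z}=R_{y,z-ty}\phi_s$. This shear preserves area and maps $[-1,1]^2$ into $[-2,2]^2$. So each of the conditions $R_{y,z}p\in\mathcal B_n$ and $\phi_sR_{y,z}p\in\mathcal B_n$ holds on a subset of $[-1,1]^2$ of area at most $1$. Hence the box $\{R_{y,z}p:|y|,|z|\le1\}$ contains a point $p'$ with $p',\phi_sp'\notin\mathcal B_n$.

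By (1), for $i+j\geq1$,
$$D_1^iD_2^j\Phi=\int_0^t(-x)^j\,db_{i+j}+O(T^{-1/2}).$$
Proposition 4 therefore gives $|D\Phi(p')|\ge\delta_1/2$, and regularity gives $|D^\alpha\Phi(p')|\le CB$ for $1\le|\alpha|\le k_0$.

Every $D^\alpha\Phi$ is $O(T^{1/2})$ on all of $M$, and $\rho^3T^{1/2}\le1$. By Taylor's formula with third-order remainder, $|D^\alpha\Phi|\le CB$ throughout the box for $1\le|\alpha|\le k_0-2$. In particular,
$$|D\Phi(p)|\ge\delta_1/2-CB\rho\ge\delta_1/3 .$$

At contributing points, the $\alpha$-th derivatives of $D\Phi/|D\Phi|^2$ are thus $O(\delta_1^{-1}(B/\delta_1)^{|\alpha|})$ for $|\alpha|\le k_0-3$, and $B/\delta_1\le\rho^{-1}$. Those of the amplitude
$$w_n(S_s\tau)\,\big((\tau\psi_nf)\circ\phi_s\big)\,\overline{\tau\psi_ng}$$
are $O(T^{2d}\rho^{-|\alpha|})$. This follows from (1), (15) and $BT^{1/2}\le T_{n-1}$.

Each integration by parts along $|D\Phi|^{-2}D\Phi\cdot D$ therefore gains a factor $CT^{-1/2}\delta_1^{-1}\rho^{-1}=CT^{-1/5}$, uniformly for $\lambda\in I$. After $10d+10$ of them, the inner integral in (13) is $O(T^{-2})$. Integration over $|s|\le T$ finishes the proof. ∎

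### Absolute continuity

A fixed smooth $f=g$ satisfies (15) for all $n$, and $\|(1-\psi_n)f\|_2\le\|f\|_\infty\|1-\psi_n\|_2$. By Lemma 5 and (14), $\sigma_{f,f}$ is absolutely continuous on $\mathbb R\setminus\{0\}$.

By (G1) and [AGH], the nilflow is uniquely ergodic, so $\phi^\tau$ is ergodic. Smooth functions are dense. Hence the spectrum is absolutely continuous on the orthogonal complement of the constants.

### Infinite multiplicity at almost every frequency

Fix $K\ge1$. We construct $K$ functions whose matrix of spectral densities is nearly diagonal.

Choose $s_0>0$ so that the cylinder $\{v+s\bar X:v\perp\bar X,\ |v|,|s|\le s_0\}$ embeds in $\mathbb T^d$. Fix non-zero smooth functions $\kappa_1,\dots,\kappa_K$ with disjoint supports in the open unit ball of $\bar X^\perp$. Fix a real smooth $\omega$, supported in $|u|<s_0\min\tau$, with $\int\omega^2=1$.

Let $n_0$ be large, let $\eta=T_{n_0}^{-6/5}$, and let $x_0\in\mathbb T^d$. If $\pi(p)=x_0+v+s\bar X$ with $v+s\bar X$ in the cylinder, put
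$$u(p)=\int_{-s}^0\tau(\phi_rp)\,dr,\qquad f_i(p)=c_i\,\kappa_i(v/\eta)\,\omega(u(p)).$$
Put $f_i=0$ elsewhere. The constants $c_i\asymp\eta^{-(d-1)/2}$ normalize $f_i$ in $L^2(\tau\mu)$.

The coordinate $v$ is constant along $Z$ and affine along $Y$, and $(\eta T_n)^{-1}\le T_n^{1/5}$ for $n\ge n_0$. So the $f_i$ satisfy (15) for all $n\ge n_0$, with $C_0$ independent of $n_0$ and $x_0$.

By the second part of (G1), an orbit leaving the section $\{s=0,\ |v|\le\eta\}$ does not return to it before time $c\eta^{-10/11}=cT_{n_0}^{12/11}$. In the resulting flow box, $\phi^\tau$ is translation in $u$, and $\tau\mu$ is the product of $du$ with a measure on the section. Hence, for $t\in\operatorname{supp}\vartheta_{n_0}$,
$$\int(f_i\circ\phi^\tau_t)\bar f_j\,\tau\,d\mu=1_{i=j}\int\omega(u+t)\omega(u)\,du .$$
For large $n_0$ this gives $\mathcal D_{\vartheta_{n_0}}[f_i,f_j]=2\pi|\hat\omega|^2\,1_{i=j}$.

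We now choose $x_0$. We have $|f_i|\le F_{x_0}:=C\eta^{-(d-1)/2}1_{\{|v|\le\eta,\,|s|\le s_0\}}$, and $\int F_{x_0}(p)^2dx_0\le C$ for every $p$. By Fubini and Cauchy–Schwarz, some $x_0$ satisfies
$$\sum_{n>n_0}\|(1-\psi_n)F_{x_0}\|_2\le C\sum_{n>n_0}\|1-\psi_n\|_2 .$$
The right side tends to $0$ as $n_0\to\infty$. By Lemma 5 and (14), the matrices $(d\sigma_{f_i,f_j}/d\lambda)_{i,j}$ converge in $L^1(I)$ to $2\pi|\hat\omega|^2\,\mathrm{Id}_K$. A subsequence converges almost everywhere.

The entire function $\hat\omega$ has only isolated zeros. So, for almost every $\lambda\in I$, one of these matrices has rank $K$. In the direct integral decomposition of the absolutely continuous subspace, that matrix is the Gram matrix of $K$ vectors in the fibre over $\lambda$. The fibre therefore has dimension at least $K$.

Since $K$ and $I$ are arbitrary, $\phi^\tau$ has Lebesgue spectrum of infinite multiplicity.

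## 7. End of the proof

In the remaining case the averaged commutator has a sign, and unique ergodicity can be used as in [FRT].

**Lemma 6.** If $\tau=\tau_0$, then $\phi^\tau$ has absolutely continuous spectrum on each $L^2_\chi$ with $\chi\ne0$.

*Proof.* The flow $\phi^\tau$ commutes with the central torus, so it preserves $L^2_\chi$. For smooth $F\in L^2_\chi$ and smooth $a$, put
$$\mathcal G[F,a]=\int e^{-i\lambda S_s\tau}(F\circ\phi_s)\,a\,d\mu,\qquad\Omega=s\chi(Z)+\lambda S_s(Y\tau).$$
By unique ergodicity, $A_s(Y\tau)\to0$ uniformly. So $|\Omega|\ge c|s|$ for $\lambda\in I$ and large $|s|$.

Since $Z\tau=0$, (1) gives $Y^jS_s\tau=O(|s|)$ and $Y^j\Omega=O(|s|)$. Integration by parts along $Y$ gives
$$\mathcal G[F,a]=\mathcal G[YF,a/(i\Omega)]+\mathcal G[F,Y(a/(i\Omega))].$$
For smooth $f\in L^2_\chi$, apply this twice with $F=\tau f$ and $a=w_n(S_s\tau)\overline{\tau f}$. Because $|w_n^{(j)}(t)|\le C_j|t|^{-j}$, the $Y$-derivatives of $a$ are bounded uniformly in $n$ and $s$. So the inner integral in (13) is $O(s^{-2})$.

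Thus $\sup_I|\mathcal D_{w_n}[f,f]|\le C/T_{n-1}$, and (14) applies. Ergodicity excludes an atom at $0$. ∎

**Proof of the Theorem.** By Proposition 2, it suffices to consider good $X$. The existence of the limit and part 1 are Lemma 1.

We prove part 2 by induction on $\nu$. If $\operatorname{var}(\tau-\tau_0)>0$, Section 6 applies.

Otherwise $\tau-\tau_0$ is a smooth coboundary by Lemma 1. So $\phi^\tau$ is conjugate to $\phi^{\tau_0}$, where $\tau_0>0$ and $\operatorname{var}(\tau_0)>0$. The variance vanishes identically on a Diophantine torus, so $\nu\ge3$. By (G3) and induction, $\phi^{\tau_0}$ has Lebesgue spectrum of infinite multiplicity on the mean-zero part of $L^2(M')$. By Lemma 6, its spectrum on the orthogonal complement of $L^2(M')$ is absolutely continuous. The direct sum has Lebesgue spectrum of infinite multiplicity.

Finally, $\operatorname{var}^{1/2}$ is a continuous seminorm on $C^\infty(M)$ by Lemma 1(a). It is not identically zero. Indeed, take a smooth non-zero $f\in L^2_\chi$ with $\chi\ne0$. As $y$ varies, the variances of the translates $f(\,\cdot\,\exp yY)$ run through all values of the Fourier transform of $t\mapsto\langle f\circ\phi_t,f\rangle$, so they cannot all vanish. Taking real or imaginary parts gives a real function of positive variance. Hence $\{\operatorname{var}>0\}$ is open and dense among positive smooth functions. ∎
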